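\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\PG}{\mathrm{PG}}
\DeclareMathOperator{\End}{End}
\title{A one percent coordinatization theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite projective plane in which Desargues' theorem always holds comes from a finite field. We show that if the theorem holds in a proportion $\epsilon$ of its instances then a proportion $\epsilon^{O(1)}$ of the incidences come from a finite field. The same is true for any graph without 4-cycles that has the parameters of a plane. We deduce this from a corresponding form of the Veblen--Young theorem, in which no configuration axiom is assumed at all. As an application, we prove a one percent version of Snowden's characterization of Jacobi sums.
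\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Recognizing finite fields}

Let $M$ be a finite abelian group of order $m \ge 2$, with dual group $\hat{M}$, and let $\delta$ be the indicator function of $1 \in M$. Snowden \cite{Sno} considers the following conditions on a function $J \colon M \times M \to \bC$:
\begin{itemize}
\item[(A)] $J(\alpha,\beta)=J(\beta,\alpha)$.
\item[(B)] $J^*(\alpha,\beta)J^*(\alpha\beta,\gamma)=J^*(\alpha,\beta\gamma)J^*(\beta,\gamma)$, where $J^*(\alpha,\beta)=J(\alpha,\beta)-\delta(\alpha)-\delta(\beta)$.
\item[(C)] $\sum_{\beta} J(\alpha_1\beta,\alpha_2\beta^{-1})J(\alpha_3\beta,\alpha_4\beta^{-1})=J(\alpha_1\alpha_4,\alpha_2\alpha_3)$.
\end{itemize}
He proves that they force $\hat{M}$ to be the multiplicative group of a finite field, and $J$ to be its Jacobi sum, divided by $m$. This is a coordinatization theorem: it produces a field from axioms that do not mention one. The classical theorems of this kind are geometric. By Hilbert \cite{Hil} and Wedderburn, a finite projective plane satisfying Desargues' theorem is the plane $\PG(2,q)$ over a finite field. By Veblen and Young \cite{VY}, every finite projective 3-space is $\PG(3,q)$.

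All three theorems need their axioms to hold without exception. The purpose of this paper is to show that a finite field is still present when the axioms hold only a small fraction of the time.

\subsection{The main theorems}

We will work with a class of graphs that is much larger than the class of projective planes.

\begin{definition}
An \defn{$n$-plane} is a bipartite graph with no 4-cycle, with at most $n^2$ vertices on each side, and with all degrees at most $n$. The vertices on the two sides are called \defn{points} and \defn{lines}, and the edges are called \defn{flags}. A \defn{Desargues configuration} consists of ten distinct labeled points and ten distinct lines, which pass through the triples
\begin{displaymath}
oaa', \quad obb', \quad occ', \quad abc'', \quad a'b'c'', \quad acb'', \quad a'c'b'', \quad bca'', \quad b'c'a'', \quad a''b''c''.
\end{displaymath}
The last line is the \defn{axis}.
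\end{definition}

A projective plane of order $n-1$ is an $n$-plane. It has $(1+o(1))n^{11}$ pairs of triangles $abc$ and $a'b'c'$ in perspective from a point $o$, and Desargues' theorem asserts that each pair has an axis. Thus the hypothesis of our first result says that Desargues' theorem holds with probability about $1/K$. In all statements, $K \ge 2$ is arbitrary and $C$ is an absolute constant.

\begin{theorem} \label{thm:plane}
Suppose that an $n$-plane contains $n^{11}/K$ Desargues configurations, or merely $n^9/K$ with a common axis. Then there is a prime power $q$, with $K^{-C}n \le q \le K^Cn$, and a subgraph with at least $K^{-C}n^3$ flags that is isomorphic to a subgraph of $\PG(2,q)$.
\end{theorem}

The converse also holds, again with polynomial bounds (Proposition~\ref{prop:converse}). Since $K$ may depend on $n$, the theorem has content even when there are only $n^{11-c}$ configurations, for a small fixed $c>0$.

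In dimension three, counting conditions alone produce a field. Let $\Phi$ be a finite set of triples, called \defn{chambers}, whose three entries are called a point, a line, and a plane. Two objects of different types are \defn{incident} if they occur in a common chamber.

\begin{theorem} \label{thm:space}
Let $n \ge 1$, and suppose that $\Phi$ satisfies the following conditions:
\begin{itemize}
\item[(V1)] Two distinct points are incident with at most one common line, and so are two distinct planes.
\item[(V2)] There are at most $Kn^3$ points and $Kn^3$ planes. A point or plane is incident with at most $Kn^2$ objects, and a line with at most $Kn$ objects.
\item[(V3)] There are at least $n^6/K$ chambers.
\end{itemize}
Then there is a prime power $q$, with $K^{-C}n \le q \le K^Cn$, and a set of at least $K^{-C}n^6$ chambers whose points, lines, and planes can be mapped injectively to those of $\PG(3,q)$ so that each of these chambers goes to a complete flag.
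\end{theorem}

Here is an outline of the proof. We declare one line to be at infinity. Three planes through it give a partial addition law, and a theorem of Gowers and Long \cite{GL} models this law in a group, up to a small error in a metric. We show that the group can be taken to be abelian, and that parallel lines are close to cosets of a subgroup. We make no attempt to remove the errors from the group. Instead, we pass to a quotient category in which they vanish, and there the slope of a line is an element of an honest ring. A sum-product argument finds a finite field inside this ring. Theorem~\ref{thm:plane} follows by building a space out of Desargues configurations.

\subsection{Jacobi sums}

Suppose that $J$ satisfies (A) and (C). The proofs of \cite[Lemmas~4.3 and~4.4]{Sno}, which do not use (B), give a set $X \subset \hat{M}^2$ such that
\begin{equation} \label{eq:X}
J(\alpha,\beta)=\frac{1}{m} \sum_{(x,y) \in X} \alpha(x)\beta(y).
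\end{equation}
We replace (B) with two conditions. The first prescribes the classical absolute values. The second asks only that the two sides of the cocycle identity be correlated; for a true Jacobi sum, its left side is $m+O(1)$.
\begin{itemize}
\item[(R)] $m|J(\alpha,\beta)|$ is $\sqrt{m+1}$, $1$, or $m-1$, according as none, one, or all of $\alpha$, $\beta$, $\alpha\beta$ are trivial.
\item[(B$'$)] $\sum_{\alpha,\beta,\gamma} J(\alpha,\beta)J(\alpha\beta,\gamma)\, \overline{J(\alpha,\beta\gamma)J(\beta,\gamma)} \ge m/K$.
\end{itemize}

\begin{theorem} \label{thm:jacobi}
Suppose $J$ satisfies {\rm (A)}, {\rm (C)}, {\rm (R)}, and {\rm (B$'$)}. Then there is a finite field $F$, with $K^{-C}m \le |F| \le K^Cm$, and there are injective maps $u$ and $v$ from subsets of $\hat{M}^2$ to $F^2$, such that
\begin{displaymath}
u_1(s)v_1(t)+u_2(s)v_2(t)=1
\end{displaymath}
for at least $K^{-C}m^3$ of the $m^2(m-1)$ pairs $s,t \in \hat{M}^2$ with $st \in X$.
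\end{theorem}

For a true Jacobi sum, $X$ is the line $x+y=1$, and $u$ and $v$ are the inclusions.

\subsection{Remarks}

The following comments place these results in context.

(a) The closest earlier work is \cite{GL}, which studies operations that are associative one percent of the time. Such an operation agrees on a dense set with a small perturbation of a group law. Green \cite{Gre} showed that the perturbation cannot be removed in general. Our theorems show that this obstruction disappears in projective geometry. The main theorem of \cite{GL} is the one deep result that we quote.

(b) Other related results start from a given algebraic structure. Sum-product theorems \cite{BKT,Tao2} and the theory of approximate rings \cite{KM} concern subsets of a ring. Bays and Breuillard \cite{BB} find projective geometries in counting problems on complex varieties. The paper \cite[\S 2.3]{KLOS} studies maps between projective spaces over a finite field that preserve almost all lines. We know of no earlier theorem that constructs a field from one percent incidence data.

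(c) Several ideas in the proof are borrowed. Obtaining coordinates from endomorphisms of the translation group is classical \cite{Art}. The use of endomorphisms up to commensurability, and the overall plan, are modeled on Hrushovski's group and field configurations; see \cite{Pil,BB}. Further credits are given where they apply.

(d) The conclusions cannot be made exact. The Hall plane of order $r^2$ is not Desarguesian, yet it differs from $\PG(2,r^2)$ in only $O(r^3)$ lines, so almost all instances of Desargues' theorem hold in it. Also, a disjoint union of two planes of similar order satisfies the hypothesis of Theorem~\ref{thm:plane}, even if their characteristics differ.

(e) We leave several questions open. We use an ultraproduct, and do not compute $C$. We do not know if Theorem~\ref{thm:plane} holds with Pappus' theorem in place of Desargues', or if a large projective plane satisfying its hypothesis must have prime power order. Theorem~\ref{thm:jacobi} makes no claim that $u$ and $v$ respect multiplication. Finally, without (B$'$) one meets the old problem of classifying finite planar neofields \cite{GJ}, on which we say nothing.

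\subsection{Conventions} \label{ss:conv}

We write $a \lesssim b$ if $a \le K^cb$ for a constant $c$, and $a \approx b$ if $a \lesssim b \lesssim a$. A number or set is \defn{small} if its size is $\lesssim 1$. A subset $S' \subset S$ is \defn{dense} if $|S'| \gtrsim |S|$. A set of triples is \defn{Latin} if any two coordinates determine the third. We use three elementary devices.

\textit{Pruning.} Given maps $S \to S_i$ for $1 \le i \le r$, repeatedly delete any fiber of the $i$th map with fewer than $|S|/(2r|S_i|)$ elements. At least half of $S$ survives. For bounded $r$, every value of the $i$th map that still occurs is then taken $\gtrsim |S|/|S_i|$ times.

\textit{Selection.} Let $u$ and $v$ be functions on $S$. If the fibers of $u$ have size $\lesssim k$, and $(u,v)$ takes $\lesssim |S|/k$ values, then $v$ is a function of $u$ on a dense subset. Indeed, after pruning with respect to $(u,v)$, each $u$ occurs with a small number of $v$'s, and we keep the most common one.

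\textit{Rectangles.} By Cauchy--Schwarz, a bipartite graph with $\lesssim n$ vertices and $\gtrsim n^2$ edges has $\gtrsim n^4$ closed walks of length four. If $n$ is not small then most of them are 4-cycles.

\section{Rough groups} \label{s:rough}

\subsection{Definitions}

In \S\S \ref{s:rough}--\ref{s:space} we work with ultraproducts along a non-principal ultrafilter on the natural numbers. An \defn{internal} set is an ultraproduct of sets, and a \defn{hyperfinite} set is an ultraproduct of finite sets. Finite combinatorics applies to hyperfinite sets by \L o\'s's theorem. We fix hyperreal numbers $K \ge 2$ and $n$, and assume that $n$ is not small; the exponent implicit in $\lesssim$ is a standard integer. Index sets, graphs, and their subsets are always hyperfinite. A bound $\lesssim$ that holds for each member of a hyperfinite collection holds uniformly, since there is a worst member.

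A \defn{$\sigma$-set} is a countable union of internal sets, and a \defn{$\sigma$-condition} is a condition that defines a $\sigma$-set. By countable saturation, a countable cover of an internal set by internal sets has a finite subcover. This has three consequences. First, $\sigma$-conditions are preserved by universal quantification over an internal set, as well as by finite conjunction, countable disjunction, and existential quantification over a $\sigma$-set. Second, if a subset of an internal set and its complement are both $\sigma$-sets then they are internal. Third, we have \defn{choice}: if for each $i$ in an internal set there is an $x$ such that $(i,x)$ satisfies a given $\sigma$-condition, then $x$ can be taken to be an internal function of $i$.

\begin{definition}
A \defn{rough set} is a quotient $S=\tilde{S}/{\sim}$, where $\tilde{S}$ and the equivalence relation $\sim$ are $\sigma$-sets. A subset of $S$ is \defn{rough} if its inverse image is a $\sigma$-set, and a map is \defn{rough} if its graph is. A \defn{rough group} or \defn{rough ring} is one whose underlying set and operations are rough. A \defn{family} in $S$ is a map $i \mapsto s_i$ from a hyperfinite set that lifts to an internal map to $\tilde{S}$.
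\end{definition}

\begin{definition}
A \defn{labeling} of a family $(s_i)_{i \in I}$ is an internal function on $I$ such that $s_i=s_j$ whenever $i$ and $j$ have the same label. We write $S \lesssim m$ if every family in $S$ has a labeling with $\lesssim m$ labels, where the exponent may depend on the family. We call $S$ \defn{negligible} if $S \lesssim 1$, and we call a rough subgroup $H \subset G$ \defn{large} if $G/H$ is negligible. A family is \defn{spread} if every internal set on which it is constant is small.
\end{definition}

By choice, rough maps take families to families, and families lift along rough surjections. Thus the bound $S \lesssim m$ passes to rough subsets and rough images. A finite intersection of large subgroups is large. A spread family in a set $S \lesssim m$ has $\lesssim m$ members, and so a spread family in a group remains spread modulo a negligible subgroup. The subgroup generated by a rough subset is rough, and, by choice, any family in it is given internally by words of bounded length in the generators.

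\subsection{Counting}

The next two lemmas take the place of Lagrange's theorem.

\begin{lemma} \label{lem:pack}
Let $(s_i)$ be a family, and let $(Z_i)$ be an internal collection of subsets of a set $Z$, each of size at least $k>0$. Suppose that $s_i=s_j$ whenever $Z_i$ meets $Z_j$. Then $(s_i)$ has a labeling with at most $|Z|/k$ labels.
\end{lemma}

\begin{proof}
Take a maximal disjoint subcollection, and label $i$ by a member that meets $Z_i$.
\end{proof}

\begin{lemma} \label{lem:count}
Let $H$ be a rough subgroup of a rough group $G$.
\begin{enumerate}[(a)]
\item If $H \lesssim h$ and $G/H \lesssim k$ then $G \lesssim hk$.
\end{enumerate}
Now suppose that $G \lesssim m$, and let $(g_t)_{t \in T}$ be a non-empty family in $G$.
\begin{enumerate}[(a),start=2]
\item If the family is spread and lies in $H$ then $G/H \lesssim m/|T|$.
\item If its image in $G/H$ is spread then $H \lesssim m/|T|$.
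\item If it is spread and $|T| \gtrsim m$, then $H$ is large if and only if some dense subfamily lies in a single coset of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given a family $(w_i)$, label it modulo $H$, and choose one index for each label. Let $r(i)$ be the index chosen for the label of $i$. Now also label the family $(w_{r(i)}^{-1}w_i)$ in $H$.

(b) Given a family $(w_i)$ in $G$, label $(w_ig_t)$ with $\lesssim m$ labels, and let $Z_i$ be the set of labels used by $i$. Then $|Z_i| \gtrsim |T|$, and $w_iH=w_jH$ if $Z_i$ meets $Z_j$. Apply Lemma~\ref{lem:pack}.

(c) Given a family $(h_i)$ in $H$, label $(g_th_i)$ with $\lesssim m$ labels. Each label is used by a small set of $t$'s, so only $\lesssim m$ pairs $(\text{label},t)$ occur. Each $i$ uses $|T|$ of these pairs, and a pair determines $h_i$. Apply Lemma~\ref{lem:pack}.

(d) One direction is the pigeonhole principle, and the other follows from (b).
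\end{proof}

The criterion in (d) is a $\sigma$-condition on any parameters on which $H$ depends roughly. This will be important below.

\subsection{The Balog--Szemer\'edi--Gowers theorem}

We need a version of this theorem for rough groups. The last step of the proof is an argument of Tao \cite{Tao1}.

\begin{lemma} \label{lem:bsg}
Let $T \subset I \times J \times Z$ be Latin, with $|I|,|J|,|Z| \lesssim n$ and $|T| \gtrsim n^2$. Let $(a_i)$, $(b_j)$, $(c_k)$ be families in a rough group, with $(b_j)$ spread, such that $a_ib_j=c_k$ for $(i,j,k) \in T$. Then there is a set $I_0$ of $\gtrsim n$ indices occurring in $T$ such that
\begin{displaymath}
\langle a_i^{-1}a_{i'} \mid i,i' \in I_0 \rangle \lesssim n.
\end{displaymath}
If $T$ varies in a hyperfinite collection then $I_0$ can be chosen as an internal function of $T$.
\end{lemma}

\begin{proof}
Prune so that each $j$ lies in $\gtrsim n$ triples, and regard $T$ as a bipartite graph on $I \sqcup J$ with edges colored by $Z$. By \cite[Corollary~6.20]{TV}, a dense bipartite graph has dense vertex sets $I' \subset I$ and $J' \subset J$ such that every vertex of $I'$ is joined to every vertex of $J'$ by $\gtrsim |I||J|$ walks of length three. Thus any $j,j' \in J'$ are joined by $\gtrsim n^5$ walks of length six. These walks have distinct color sequences in $Z^6$, and the color sequence determines $b_j^{-1}b_{j'}$. By Lemma~\ref{lem:pack}, the family $(b_j^{-1}b_{j'})_{j,j' \in J'}$ has a labeling with $\lesssim n$ labels.

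By Cauchy--Schwarz, there are $\gtrsim n^3$ pairs of triples $(i,j,k)$ and $(i_0,j',k)$ with $j,j' \in J'$. We can therefore fix $i_0$ and a set $I_0$ of size $\gtrsim n$ such that each $i \in I_0$ occurs with $i_0$ in $\gtrsim n$ pairs. So far we have used only $T$, which gives the final claim. Each $s=a_{i_0}^{-1}a_i$ with $i \in I_0$ now has $\gtrsim n$ expressions $b_{j'}b_j^{-1}$, in which $j,j' \in J'$ determine one another. The same holds for $s^{-1}$ and for~1.

Consider a family of words $w=s_1 \cdots s_r$ in these elements, with $r$ standard. Fix $j_0 \in J'$. Each word has $\gtrsim n^r$ expressions
\begin{displaymath}
b_{j_0}^{-1}wb_{j_0}=(b_{j_0}^{-1}b_{j'_1})(b_{j_1}^{-1}b_{j'_2}) \cdots (b_{j_r}^{-1}b_{j_0}).
\end{displaymath}
The labels of the $r+1$ factors determine the value of $w$. For a given word, they also determine $j'_1, j_1, j'_2, \ldots$ in turn, up to a small number of choices, since $(b_j)$ is spread. Each word thus uses $\gtrsim n^r$ of the $\lesssim n^{r+1}$ label sequences, and Lemma~\ref{lem:pack} applies.
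\end{proof}

\section{Constructing a group} \label{s:group}

In this section, $\Omega$ is a set of $\gtrsim n^4$ arrays
\begin{displaymath}
(\ell_{ij})=\begin{pmatrix} x & x' & x'' \\ y & y' & y'' \\ z & z' & z'' \end{pmatrix}.
\end{displaymath}
We assume that each entry takes $\lesssim n$ values, and that each of the three rows and three columns ranges over a Latin set. Let $\nu$ be an infinite hypernatural number such that $n$ exceeds every standard power of $K^{\nu^{25\nu}}$. We will establish the following result.

\begin{proposition} \label{prop:group}
After replacing $K$ by $K^{\nu^{25\nu}}$, and $\Omega$ by a dense subset, there is a rough abelian group $A \lesssim n$, and there are spread families $\iota_{ij}$ in $A$, such that
\begin{displaymath}
\iota_{1j}(\ell_{1j})+\iota_{2j}(\ell_{2j})=\iota_{3j}(\ell_{3j})
\end{displaymath}
for every array and for $j=1,2$.
\end{proposition}

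An \defn{octahedron} in a Latin set consists of eight of its members of the form $(x_i,y_j,z_{ij})$ and $(\bar{x}_i,\bar{y}_j,z_{ij})$, for $i,j \in \{1,2\}$. Coincidences are allowed.

\begin{theorem}[{Gowers--Long \cite[Theorem~1.9]{GL}}] \label{thm:GL}
Let $T$ be a Latin subset of a product of three sets of size $N$, with at least $\epsilon N^5$ octahedra, and let $\nu$ be a positive integer. Then there is a group with a bi-invariant metric (which may take the value $\infty$), and there are maps $\phi$, $\psi$, $\chi$ from the three sets to it, with the following properties. Each map sends distinct elements to points at distance at least~$1$, and $\phi(x)\psi(y)$ is within $1/\nu$ of $\chi(z)$ for at least $\epsilon^{\nu^{25\nu}}N^2$ triples $(x,y,z) \in T$.
\end{theorem}

A \defn{model} is a rough group $G$ with spread families $\phi$, $\psi$, $\chi$ such that $\phi(x)\psi(y)=\chi(z)$ for every array. In each lemma below we allow $\Omega$ to be replaced by a dense subset. After every such replacement we prune, so that each value of an entry occurs in $\gtrsim n^3$ arrays, and each value of a row or column in $\gtrsim n^2$ arrays. Keeping $\gtrsim n$ values of an entry, or $\gtrsim n^2$ values of a row or column, then keeps a dense subset. Note that any two columns determine the array.

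\begin{lemma}
A model exists, after the stated replacement of $K$.
\end{lemma}

\begin{proof}
Write an array as a triple of columns. By Cauchy--Schwarz, there are $\gtrsim n^5$ pairs of arrays $(e,s,r)$ and $(\bar{e},s,\bar{r})$ in which $r$ and $\bar{r}$ have the same last entry. Fix $r$ occurring in $\gtrsim n^3$ pairs. There are then $\lesssim n$ possibilities for $\bar{r}$, and $\gtrsim n$ of them occur with $\gtrsim n^2$ columns $e$. For fixed $\bar{r}$, the map $e \mapsto \bar{e}$ acts on each entry separately, and fixes the last entry. Each of the $\gtrsim n^4$ rectangles in its domain therefore gives an octahedron. Since $e$, $\bar{e}$, and $r$ determine $\bar{r}$, the set of first columns has $\gtrsim n^5$ octahedra.

Pad the three sets to a common size and apply Theorem~\ref{thm:GL}, by \L o\'s's theorem, with our infinite $\nu$. The elements within $k/\nu$ of the identity, for some standard $k$, form a normal subgroup that is a $\sigma$-set. Let $G$ be the quotient. The three maps to $G$ are injective, and $\phi(x)\psi(y)=\chi(z)$ holds for $\gtrsim n^2$ first columns, with the new value of $K$.
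\end{proof}

\begin{lemma} \label{lem:shrink}
There is a model with $G \lesssim n$. In any model, $G$ can be replaced by any large subgroup.
\end{lemma}

\begin{proof}
Suppose $H$ is a rough subgroup, and $\phi(x) \in aH$ on a dense set of arrays. Restrict to that set. Any occurring $z_0$ lies in $\gtrsim n$ first columns, and their entries $y$ satisfy $\psi(y) \in Hb$, where $b=a^{-1}\chi(z_0)$. Restrict to these $y$. Then $a^{-1}\phi$, $\psi b^{-1}$, and $a^{-1}\chi b^{-1}$ make $H$ into a model. This applies to the subgroup from Lemma~\ref{lem:bsg}, and to any large subgroup.
\end{proof}

The next proof is a counting form of the Eckmann--Hilton argument.

\begin{lemma} \label{lem:central}
There is a model with $G \lesssim n$ in which every element has a large centralizer.
\end{lemma}

\begin{proof}
Start with a model $G \lesssim n$. Fix values of $x'$ and $y''$ shared by $\gtrsim n^2$ arrays. On these arrays, $x$ is an injective function of $z''$, and $y$ is an injective function of $z'$. Thus $\chi(z)=g(z'')u(z')$ for $\gtrsim n^2$ third rows, where $g$ and $u$ are spread families. Restrict $\Omega$ to the arrays having one of these third rows, and repeat the argument with $x''$ and $y'$ fixed. We obtain families $v$ and $h$ such that
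\begin{displaymath}
g(z'')u(z')=v(z')h(z'')
\end{displaymath}
on a set of $\gtrsim n^2$ pairs $(z',z'')$. Some pair $(z'_0,z''_0)$ is a corner of $\gtrsim n^2$ rectangles in this set. If $(z',z'')$ is the opposite corner then both $g(z'')$ and $g(z''_0)$ conjugate $u(z')u(z'_0)^{-1}$ to $v(z')v(z'_0)^{-1}$. Hence $g(z''_0)^{-1}g(z'')$ commutes with $u(z')u(z'_0)^{-1}$.

By Lemma~\ref{lem:count}(b), we get a spread family of $\gtrsim n$ elements $g(z''_0)^{-1}g(z'')$ with large centralizers, and the subgroup that they generate is large. All of its elements have large centralizers. Now apply Lemma~\ref{lem:shrink}.
\end{proof}

The following is a variant of P.~M.~Neumann's theorem on commuting probability \cite{Neu}.

\begin{lemma} \label{lem:neumann}
For $G$ as in Lemma~\ref{lem:central}, the commutator subgroup is negligible.
\end{lemma}

\begin{proof}
It suffices to give each family of commutators $[a_i,b_i]=a_ib_ia_i^{-1}b_i^{-1}$ a labeling with a small number of labels. If $u$ commutes with $b_i$, and $v$ commutes with $a_iu$, then $[a_iu,b_iv]=[a_i,b_i]$. Apply Lemma~\ref{lem:count}(d) to the family $\phi$. By choice, we can internally assign to each $i$ a spread family of $\gtrsim n$ such elements $u$, and to each $(i,u)$ a spread family of $\gtrsim n$ such elements $v$. Label the families $(a_iu)$ and $(b_iv)$, using $\lesssim n$ labels for each. Every $i$ uses $\gtrsim n^2$ pairs of labels, and a pair determines the commutator. Apply Lemma~\ref{lem:pack}.
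\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:group}]
By Lemma~\ref{lem:neumann}, the group $A=G/[G,G]$ is a model, which settles $j=1$. Fix a value of the third column. On the $\gtrsim n^2$ arrays containing it, $\ell_{i1}$ and $\ell_{i2}$ determine one another, and we put $\iota_{i2}(\ell_{i2})=\iota_{i1}(\ell_{i1})$. The equation for $j=2$ then holds for $\gtrsim n^2$ second columns. Keep all arrays with one of these second columns.
\end{proof}

\section{Constructing a field} \label{s:field}

\subsection{Endomorphisms} \label{ss:end}

Rough abelian groups and rough homomorphisms form an abelian category. The negligible groups form a Serre subcategory by Lemma~\ref{lem:count}(a). Let $\cA$ be the quotient category.

Suppose that $\Lambda \subset W \times W$ is a rough subgroup whose first projection $p_1$ has negligible kernel and cokernel. We say that $\Lambda$ \defn{represents} the element $p_2p_1^{-1}$ of $\End_{\cA}(W)$. The quotient functor is exact, and so it preserves images and fiber products. It follows that sums, differences, and composites of relations represent the corresponding endomorphisms, and that the transpose represents the inverse when there is one. It also follows that $\Lambda$ and $\Lambda'$ represent the same endomorphism if and only if $p_1(\Lambda \cap \Lambda')$ is large.

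\begin{lemma} \label{lem:ring}
Let $W \lesssim n$ be a rough abelian group containing a spread family with $\gtrsim n$ members. Let $S$ be hyperfinite, and let $\Lambda \subset S \times W \times W$ be a rough subset whose slices represent endomorphisms $y_s$. Then the subring of $\End_{\cA}(W)$ generated by the $y_s$ is a non-zero rough ring, in which $(y_s)$ is a family.
\end{lemma}

\begin{proof}
The formal ring expressions in the elements of $S$, of standard length, form a $\sigma$-set. Each has a representing relation, which depends roughly on the expression. By Lemma~\ref{lem:count}(d), it is a $\sigma$-condition for two expressions to give the same endomorphism. The ring is non-zero because $W$ is not negligible.
\end{proof}

\subsection{Subfields}

Let $R$ be a non-zero rough ring, not assumed to be commutative. Let $D$ and $Z$ be sets of size $\lesssim n$, and suppose that we are given the following data:
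\begin{enumerate}[(i)]
\item A family $(m_d)_{d \in D}$ in $R$, and a graph on $D$ with small independence number, such that $m_d-m_e$ is a unit whenever $de$ is an edge. In particular, $(m_d)$ is spread.
\item A spread family of units $(\lambda_z)_{z \in Z}$.
\item A set $Q \subset Z \times D^3$ of size $\gtrsim n^3$, whose slice over each $z$ is Latin, such that
\begin{equation} \label{eq:ratio}
m_{\beta}-m_{\gamma}=\lambda_z(m_{\alpha}-m_{\gamma}) \qquad \text{for all $(z,\alpha,\beta,\gamma) \in Q$.}
\end{equation}
\end{enumerate}

\begin{proposition} \label{prop:field}
There is a subring $F \subset R$ that is a hyperfinite field with $|F| \approx n$, an element $m_* \in R$, and a unit $u$, with the following property. Put $t_d=(m_d-m_*)u^{-1}$. Then $\lambda_z$, $t_{\alpha}$, $t_{\beta}$, $t_{\gamma}$ are internal $F$-valued functions on a dense subset of $Q$.
\end{proposition}

The proof adapts the sum-product arguments of \cite{BKT,Tao2}. We shrink $Q$ several times, and prune at the outset and after each step, so that each value of each coordinate occurs in $\gtrsim n^2$ tuples. The letters $z$, $\alpha$, $\beta$, $\gamma$, with any decorations, range over the values that currently occur in their respective positions. There are always $\gtrsim n$ of each.

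\begin{lemma} \label{lem:U}
After shrinking $Q$, there is a rough additive subgroup $U \lesssim n$ and a unit $g$ such that all $m_{\alpha}-m_{\alpha'}$ and all $g(m_{\beta}-m_{\beta'})$ belong to $U$.
\end{lemma}

\begin{proof}
On any slice we have $\lambda_zm_{\alpha}-m_{\beta}=(\lambda_z-1)m_{\gamma}$. Since $\lambda_z$ is a unit, Lemma~\ref{lem:bsg} gives $\gtrsim n$ values of $\alpha$ such that the differences $m_{\alpha}-m_{\alpha'}$ generate a group $U \lesssim n$. Restrict to these values. Some pair $(z,\gamma)$ then occurs with $\gtrsim n$ values of $\beta$, and for these $m_{\beta}-m_{\beta'} \in \lambda_zU$. Restrict to them, and put $g=\lambda_z^{-1}$.
\end{proof}

For $y \in R$, put $U_y=\{w \in U \mid yw \in U\}$, and define
\begin{displaymath}
F=\{ y \in R \mid \text{$U_y$ is large in $U$} \}.
\end{displaymath}
By Lemma~\ref{lem:count}(d), we have $y \in F$ if and only if $y(m_{\alpha}-m_{\alpha'}) \in U$ for all $\alpha$ and $\alpha'$ in some set of size $\gtrsim n$. Thus $F$ is rough. It contains $g\lambda_z$ for every $z$, since some pair $(z,\gamma)$ occurs with $\gtrsim n$ values of $\alpha$.

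\begin{lemma} \label{lem:F1}
We have the following:
\begin{enumerate}[(a)]
\item $F$ is a subring. If $y \in F$ is a unit of $R$ then $y^{-1} \in F$.
\item Every spread family in $F$ has $\lesssim n$ members.
\item After shrinking $Q$, there is a unit $u$ such that all $m_{\alpha}-m_{\alpha'}$ and all $g(m_{\beta}-m_{\beta'})$ belong to $Fu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $y,y' \in F$. The group $U_{y-y'}$ contains $U_y \cap U_{y'}$, and $U_{yy'}$ contains the kernel of $y' \colon U_{y'} \to U/U_y$. Both are therefore large. If $y$ is a unit then $U_{y^{-1}}=yU_y$ contains a spread family with $\gtrsim n$ members, and so it is large.

(b) Let $(y_s)$ be a family in $F$. For each $s$, choose a set of $\gtrsim n$ values of $\alpha$ witnessing $y_s \in F$. By Tur\'an's theorem, this set spans $\gtrsim n^2$ edges. Some edge is thus spanned for a dense set of $s$, and it gives a unit $u$ with $y_su \in U$ for these $s$. If $(y_s)$ is spread then so is $(y_su)$, and the claim follows from $U \lesssim n$.

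(c) Apply the previous paragraph to $(g\lambda_z)$. The group $Fu \cap U$ contains a spread family with $\gtrsim n$ members, and so it is large in $U$. Now use the pigeonhole principle.
\end{proof}

\begin{lemma} \label{lem:F2}
$F$ is a hyperfinite field, and $|F| \approx n$.
\end{lemma}

\begin{proof}
Let $y \in F$. The subgroup $\{(w,yw) \mid w \in U_y\}$ of $U^2$ contains a spread family with $\gtrsim n$ members, so the quotient is $\lesssim n$ by Lemma~\ref{lem:count}(b). There is therefore a set of $\gtrsim n$ pairs $(\alpha,\alpha')$ on which $m_{\alpha'}-ym_{\alpha}$ is constant. Any two of these pairs satisfy
\begin{equation} \label{eq:quot}
y(m_{\alpha_1}-m_{\alpha_2})=m_{\alpha'_1}-m_{\alpha'_2}.
\end{equation}
Each $\alpha$ is the first entry of a small number of pairs, as $(m_d)$ is spread. We can thus arrange that $\alpha_1\alpha_2$ is an edge, and then $y=(m_{\alpha'_1}-m_{\alpha'_2})(m_{\alpha_1}-m_{\alpha_2})^{-1}$. Conversely, every such quotient lies in $F$, by Lemma~\ref{lem:F1}(a,c). Hence $F$ is the set of values of a single family.

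Now suppose $y \ne 0$. By \eqref{eq:quot}, the $\alpha$'s paired with a given $\alpha'$ form an independent set, which is small. We can thus arrange instead that $\alpha'_1\alpha'_2$ is an edge, and so $y$ has a right inverse in $R$. It follows that $F$ has no zero divisors. It also follows that, for $y \in F$, both $y=0$ and $y \ne 0$ are $\sigma$-conditions. Equality and the graphs of the ring operations are therefore internal on the index set of our family. Thus $F$ is a hyperfinite domain, and every family in $F$ is an internal map. By Wedderburn's theorem, $F$ is a field. Finally, $|F| \lesssim n$ by Lemma~\ref{lem:F1}(b), and $|F| \gtrsim n$ since $(g\lambda_z)$ is spread.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
Fix $\alpha_0$ and $\beta_0$, and put $m_*=m_{\alpha_0}$. The elements $t_{\alpha}$, $g(t_{\beta}-t_{\beta_0})$, and $g\lambda_z$ lie in $F$. By \eqref{eq:ratio}, so does $g(t_{\beta_0}-t_{\gamma})+g\lambda_zt_{\gamma}$ whenever $z$ and $\gamma$ occur together. Each $\gamma$ occurs with $\gtrsim n$ values of $z$, and hence with two values of $g\lambda_z$. Subtracting, we find $t_{\gamma} \in F$, and then $g(t_{\beta_0}-t_{\gamma}) \in F$. Comparing two distinct values of $t_{\gamma}$ gives $g \in F$. Thus $\lambda_z \in F$, and $t_{\beta} \in F$ by \eqref{eq:ratio}.
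\end{proof}

\section{Spaces} \label{s:space}

We now prove Theorem~\ref{thm:space}. Suppose it is false, and take the ultraproduct of counterexamples for $C=1,2,\ldots$. We obtain a hyperfinite $\Phi$ satisfying the hypotheses, and an infinite $\omega$ such that the conclusion fails for $C=\omega$. We have $n^6>K^{\omega}$, as otherwise one chamber and $q=2$ would do. Choose an infinite $\nu$ with $\nu^{26\nu} \le \omega$. Every standard power of $K^{\nu^{25\nu}}$ is then less than $K^{\omega/6}$. We may therefore apply Proposition~\ref{prop:group} once, and it suffices to prove the conclusion with the new $K$ and a standard exponent.

\subsection{A line at infinity} \label{ss:infty}

We write $xy$ for the line through distinct points $x$ and $y$. By (V1), two distinct lines have at most one common point and at most one common plane.

There are $\lesssim n^5$ incident pairs, so we can prune $\Phi$ until each lies in $\gtrsim n$ chambers. There are then $\approx n^4$ lines. A point $x$ and a plane $\pi$ lie in $\lesssim n$ chambers, since each such chamber supplies $\gtrsim n$ other points of $\pi$ on its line, and these sets of points are disjoint.

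A \defn{frame} is a tuple $(L,d,\pi,\ell,x,\sigma,N)$, with $d \ne x$, $\pi \ne \sigma$, and $L \ne \ell \ne N$, such that
\begin{displaymath}
(d,L,\pi), \quad (d,\ell,\pi), \quad (x,\ell,\pi), \quad (d,\ell,\sigma), \quad (x,\ell,\sigma), \quad (x,N,\sigma)
\end{displaymath}
are chambers. For each $\ell$, counting rectangles gives $\gtrsim n^4$ choices for the middle four chambers. There are thus $\gtrsim n^{10}$ frames. Fix $L$ occurring in $\gtrsim n^6$ of them, and from now on consider only these. Each of $d$ and $\pi$ now takes $\lesssim n$ values. The line $\ell$ determines both of them, and we call $d$ its \defn{direction}.

By (V1), a frame is determined by $(N,\pi,\sigma)$, and also by $(N,d,x)$. Thus each pair $(N,\pi)$ or $(N,d)$ lies in $\lesssim n$ frames, and each $x$ in $\lesssim n^3$ frames. On the other hand, $(\pi,x,N)$ and $(d,\sigma,N)$ take $\lesssim n^5$ values, and $(\pi,x)$ takes $\lesssim n^3$ values. By selection, we can pass to a dense set of frames on which
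\begin{displaymath}
x=x(N,\pi), \qquad \sigma=\sigma(N,d), \qquad \pi=\pi(x)
\end{displaymath}
are functions. A frame is now determined by $(N,\pi,d)$, and also by its chamber $(x,N,\sigma)$. Prune so that each $(N,d)$ lies in $\gtrsim n$ frames, and each $(x,d)$ in $\gtrsim n^2$ frames.

A \defn{flag of $\pi$} is a pair $(x,d)$ that occurs in a frame with $\pi$. We regard it as an edge from the point $x$ to the line $xd$. The flags of $\pi$ form a graph without 4-cycles, with $\lesssim n^2$ vertices, degrees $\lesssim n$, and $\lesssim n$ lines in each direction.

Let $f$ be a point such that $\pi$, $\pi'$, and $\pi(f)$ are distinct. We say that $f$ \defn{matches} a flag $(x,d)$ of $\pi$ with a flag $(x',d)$ of $\pi'$ if, for some $N$, each of $(N,d,x)$, $(N,d,x')$, $(N,d,f)$ comes from a frame. This is projection from $f$, and it is symmetric in the two planes. Since $N=fx$, the point $x'$ depends only on $f$ and $x$, and we write $x'=f(x)$.

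\begin{lemma} \label{lem:proj}
We have the following:
\begin{enumerate}[(a)]
\item The partial map $x \mapsto f(x)$ is injective, and flags with a common line are matched with flags with a common line.
\item If $x \ne y$ then $f$ is determined by $x$, $y$, $f(x)$, and $f(y)$.
\item Let $\Gamma$ be a set of $\gtrsim n^3$ flags of $\pi$. For some $\pi'$, there are $\gtrsim n^6$ triples $(f,x,d)$ such that $(x,d) \in \Gamma$ and $f$ matches $(x,d)$ with a flag of $\pi'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Injectivity follows from symmetry. The plane $\sigma(N,d)$ is the one containing the distinct lines $xd$ and $fd$, and $x'd$ is its common line with $\pi'$.

(b) The lines $xf(x)$ and $yf(y)$ pass through $f$. They are distinct since $x(N,\pi)$ is a function.

(c) Each flag gives $\gtrsim n^2$ choices of $N$, and then $\gtrsim n^2$ choices of $\pi'$ and $\pi(f)$. Take the most common $\pi'$.
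\end{proof}

A \defn{fan} in a set of flags consists of three distinct paths of length three from a line $k$ to a point $x$. Thus there are distinct points $a,b,z$ on $k$, and the four lines $k$, $xa$, $xb$, $xz$ are distinct. Any two of these lines meet at a point of the fan, so their directions are also distinct.

\begin{lemma} \label{lem:fan}
Any set of $\gtrsim n^3$ flags of $\pi$ contains $\gtrsim n^7$ fans.
\end{lemma}

\begin{proof}
Prune to minimum degree $\gtrsim n$. There are then $\gtrsim n^5$ paths of length three, and only $\lesssim n^4$ pairs of endpoints. The claim follows by convexity.
\end{proof}

\subsection{Translations}

We next identify parallel lines with cosets.

\begin{lemma} \label{lem:linear}
There is a plane $\pi_1$, a set $\Gamma_1$ of its flags, a rough abelian group $V \lesssim n^2$, a spread family $\iota$ in $V$ indexed by the points of $\Gamma_1$, and subgroups $V_d \lesssim n$ depending roughly on $d$, such that:
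\begin{enumerate}[(a)]
\item $\Gamma_1$ uses $\gtrsim n$ directions, and has $\gtrsim n^2$ flags in each of them.
\item If $(x,d)$ and $(y,d)$ are flags of $\Gamma_1$ with the same line then $\iota(x)-\iota(y) \in V_d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose distinct $\pi_1,\pi_2,\pi_3$ such that $\gtrsim n^5$ pairs $(N,d)$ form a frame with each $\pi_i$. Call these pairs good, and prune so that each $N$ lies in $\gtrsim n$ of them. Choose distinct $d_1,d_2,d_3$ such that $\gtrsim n^4$ lines $N$ form a good pair with each $d_j$. For such an $N$, put $x_i=x(N,\pi_i)$ and $\ell_{ij}=x_id_j$. Two entries in row $i$ of this array determine $x_i$, and so the third entry. Two entries in column $j$ determine $\sigma(N,d_j)$, and so the third entry. The array determines $N=x_1x_2$. We can thus apply Proposition~\ref{prop:group}. Put
\begin{displaymath}
V=A^2, \qquad \iota_i(x)=(\iota_{i1}(xd_1),\iota_{i2}(xd_2)).
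\end{displaymath}
These families are spread, since $xd_1$ and $xd_2$ determine $x$. We have
\begin{equation} \label{eq:add}
\iota_1(x_1)+\iota_2(x_2)=\iota_3(x_3)
\end{equation}
for $\gtrsim n^4$ lines $N$. Keep the $\gtrsim n^5$ good pairs involving these lines, and prune so that each value of $(d,x_2)$, and each value of $(d,\sigma(N,d))$, comes from $\gtrsim n^2$ pairs.

For each remaining $d$, choose one $\sigma$ occurring with it. The resulting triples $(x_1,x_2,x_3)$ form a Latin set of size $\gtrsim n^2$, and each $x_i$ lies on the common line of $\sigma$ and $\pi_i$. Lemma~\ref{lem:bsg} gives a set $Y_d$ of $\gtrsim n$ points $x_2$, depending internally on $d$, such that the differences of their images under $\iota_2$ generate a group $V_d \lesssim n$.

For each $d$ there are $\gtrsim n^3$ pairs $(N,d)$ with $x_2 \in Y_d$. The line $x_2d$ is the same for all of them. Hence $x_1d$ determines $\sigma(N,d)$ and $x_3d$, which leaves $\lesssim n$ possibilities for $x_3$. For each line $x_1d$, keep only the most common $x_3$. There remain $\gtrsim n^2$ pairs for each $d$, and they have distinct points $x_1$, since $N=x_1x_3$. Let $\Gamma_1$ consist of the resulting flags $(x_1,d)$, and put $\iota=\iota_1$. Then (b) follows from \eqref{eq:add}.
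\end{proof}

Each $V_d$ contains a spread family with $\gtrsim n$ members, since some line of direction $d$ has $\gtrsim n$ flags in $\Gamma_1$. Put $P_d=\{x \mid (x,d) \in \Gamma_1\}$. Let $\eta=K^{-c}$, where $c$ is a sufficiently large standard integer, and call distinct directions $d$ and $e$ \defn{transverse} if $|P_d \cap P_e| \ge \eta n^2$. The $P_d$ are dense subsets of one set, so inclusion--exclusion shows that the transversality graph has small independence number.

\begin{lemma} \label{lem:transverse}
If $d$ and $e$ are transverse then $V_d \oplus V_e \to V$ is an isomorphism in $\cA$.
\end{lemma}

\begin{proof}
Regard $x \in P_d \cap P_e$ as an edge joining $xd$ to $xe$. This graph has $\lesssim n$ vertices and $\gtrsim n^2$ edges, and has no multiple edges by (V1). Prune to minimum degree $\gtrsim n$, and fix an edge $x_0$. There are $\gtrsim n^2$ pairs of edges $(y,x)$ with $yd=x_0d$ and $xe=ye$, and their entries $x$ are distinct. The family $(\iota(y)-\iota(x_0),\iota(x)-\iota(y))$ in $V_d \oplus V_e$ thus has spread image in $V$. By Lemma~\ref{lem:count}(b,c), the cokernel and kernel are negligible.
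\end{proof}

\subsection{Slopes}

Let $F$ be a hyperfinite field. A \defn{chart} on a set of flags consists of injective internal maps $\phi=(\phi_1,\phi_2)$ from its points to $F^2$, and $d \mapsto t_d$ from its directions to $F$, such that $\phi_2(x)-t_d\phi_1(x)$ depends only on the line of the flag $(x,d)$.

\begin{lemma} \label{lem:chart}
Some set $\Gamma_0$ of $\gtrsim n^3$ flags of some plane $\pi_0$ has a chart with $|F| \approx n$.
\end{lemma}

\begin{proof}
\textit{Step 1: choosing fans.} Apply Lemma~\ref{lem:proj}(c) to $\Gamma_1$, and call the second plane $\pi_0$. We regard each $f$ as a partial map from $\pi_0$ to $\pi_1$. Let $\Gamma_f$ be the set of flags that it matches with flags of $\Gamma_1$. There are $\gtrsim n^3$ points $f$ with $|\Gamma_f| \gtrsim n^3$, and each such $\Gamma_f$ has $\gtrsim n^7$ fans.

If two lines of a fan meet at $y$ and have directions $d$ and $e$, then $f(y) \in P_d \cap P_e$. For a given $f$, there are thus $\lesssim \eta n^4$ such triples $(y,d,e)$ with $d$ and $e$ not transverse. Each extends to $\lesssim n^3$ fans. These bounds do not involve $c$ except through $\eta$. So if $c$ is large then at least half of the fans have pairwise transverse directions, and we consider only those.

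Fix $a$ and $b$ such that there are $\gtrsim n^6$ triples $(f,z,x)$ for which $(a,b,z,x)$ is a fan in $\Gamma_f$. Call these triples admissible. Write $\infty$ for the direction of $ab$, and $\alpha$, $\beta$, $\gamma$ for those of $xa$, $xb$, $xz$.

\textit{Step 2: the ring.} Put $W=V_{\infty}$, and let $D$ be the set of directions transverse to $\infty$. For $d \in D$, the map $V_d \to V/W$ is invertible in $\cA$, and so defines a section $s_d \colon V/W \to V$. If $d,e \in D$ are transverse then $s_d-s_e \colon V/W \to W$ is invertible. Indeed, its composite with the isomorphism $W \to V/V_e$ is the isomorphism $V/W \cong V_d \to V/V_e$. For $\alpha,\beta,\gamma \in D$ with $\alpha$ transverse to $\gamma$, we can thus define
\begin{displaymath}
\lambda(\alpha,\beta,\gamma)=(s_{\beta}-s_{\gamma})(s_{\alpha}-s_{\gamma})^{-1} \in \End_{\cA}(W).
\end{displaymath}
It is represented by the relation
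\begin{displaymath}
\Lambda(\alpha,\beta,\gamma)=W^2 \cap \{ (v-v'',v'-v'') \mid v \in V_{\alpha},\ v' \in V_{\beta},\ v'' \in V_{\gamma} \}.
\end{displaymath}
Fix transverse $e_0,e_1 \in D$, and put $m_d=\lambda(e_1,d,e_0)$. Then
\begin{displaymath}
\lambda(\alpha,\beta,\gamma)=(m_{\beta}-m_{\gamma})(m_{\alpha}-m_{\gamma})^{-1}.
\end{displaymath}
Let $R$ be the ring generated by the $m_d$, and by the $(m_d-m_e)^{-1}$ for transverse $d$ and $e$. It is a non-zero rough ring by Lemma~\ref{lem:ring}.

\textit{Step 3: the ratio depends only on $z$.} If $(f,z,x)$ is admissible then, by Lemmas~\ref{lem:proj}(a) and~\ref{lem:linear}(b), the relation $\Lambda(\alpha,\beta,\gamma)$ contains
\begin{equation} \label{eq:witness}
\big( \iota f(a)-\iota f(z),\ \iota f(b)-\iota f(z) \big).
\end{equation}
This element does not involve $x$. By Cauchy--Schwarz, there are $\gtrsim n^8$ tuples $(f,z,x,y)$ with $(f,z,x)$ and $(f,z,y)$ admissible. We can therefore fix $y$, and a set of $\gtrsim n^3$ pairs $(z,x)$, such that each pair occurs with $y$ for $\gtrsim n^3$ points $f$. For a given pair, $\gtrsim n$ of these points have the same $f(z)$, and they have distinct $f(a)$ by Lemma~\ref{lem:proj}(b). The first coordinates of \eqref{eq:witness} then form a spread family with $\gtrsim n$ members. By Lemma~\ref{lem:count}(b) and \S \ref{ss:end}, the fans given by $(z,x)$ and $(z,y)$ define the same endomorphism. Call it $\lambda_z$. We have shown that \eqref{eq:ratio} holds for $\gtrsim n^3$ pairs $(z,x)$.

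\textit{Step 4: the field.} Prune so that each $z$ is paired with $\gtrsim n^2$ points $x$. For fixed $z$, any two of $\alpha$, $\beta$, $\gamma$ determine $x$, and so the third. By transversality, $\lambda_z$ and $1-\lambda_z=(m_{\alpha}-m_{\beta})(m_{\alpha}-m_{\gamma})^{-1}$ are units.

We claim that $(\lambda_z)$ is spread. Suppose it is constant on $Z'$. Some $x$ is paired with $\gtrsim |Z'|$ members of $Z'$, and these give distinct directions $\gamma$. The equation $(1-\lambda_z)m_{\gamma}=m_{\beta}-\lambda_zm_{\alpha}$ shows that they all have the same $m_{\gamma}$. No two of them are therefore transverse, and so $Z'$ is small.

Proposition~\ref{prop:field} now gives $F$ and the $t_d$, on a dense set of pairs $(z,x)$. Let $\Gamma_0$ consist of the corresponding flags $(x,\gamma)$. The line $x\gamma$ determines $z$, so there are $\gtrsim n^3$ of them. Put
\begin{displaymath}
\phi(x)=\Big( \frac{1}{t_{\alpha}-t_{\beta}}, \frac{t_{\alpha}}{t_{\alpha}-t_{\beta}} \Big).
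\end{displaymath}
Then $\phi_2(x)-t_{\gamma}\phi_1(x)=(1-\lambda_z)^{-1}$ depends only on the line. The maps $t$ and $\phi$ have small fibers. Keeping the member of each fiber with the most flags, first for $t$ and then for $\phi$, makes them injective.
\end{proof}

\subsection{The embedding}

We finish the proof of Theorem~\ref{thm:space} by viewing the points of the space as maps between two coordinatized planes.

Apply Lemma~\ref{lem:proj}(c) to $\Gamma_0$, to get a plane $\pi'$ and $\gtrsim n^6$ triples $(f,x,d)$. Prune so that each $f$, and each flag $(f(x),d)$, comes from $\gtrsim n^3$ triples. Fix one occurring point $f_0$. Its triples give $\gtrsim n^3$ flags of $\pi'$, on which $\phi'=\phi \circ f_0^{-1}$ and $t$ form a chart. Keep the $\gtrsim n^6$ triples for which $(f(x),d)$ is one of these flags. Prune so that each $f$ lies in $\gtrsim n^3$ triples, and each $(f,x)$ in $\gtrsim n$ triples.

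Consider one $f$. By Lemma~\ref{lem:fan}, there are $a$ and $b$ that lie in fans of its flags with $\gtrsim n^2$ points $x$. The vectors $\phi(a)-\phi(b)$ and $\phi'f(a)-\phi'f(b)$ are non-zero and parallel. There is thus a unique $(\rho,v) \in F \times F^2$ such that
\begin{equation} \label{eq:line}
\rho\phi(x)+v=\phi'(f(x))
\end{equation}
holds for $x=a$ and $x=b$. It also holds for each of our $\gtrsim n^2$ points $x$, since both sides lie on the lines through $\phi'f(a)$ and $\phi'f(b)$ with the distinct slopes $t_{\alpha}$ and $t_{\beta}$. Keep only the triples with such an $x$. There are $\gtrsim n^6$ in all, and they give distinct chambers $(f,N,\sigma)$, where $N=fx$ and $\sigma=\sigma(N,d)$.

We now map these chambers to the affine space $F^3$. Send $f$ to $(\rho,v)$. The line $N$ determines $x=x(N,\pi_0)$ and $x'=x(N,\pi')$, and we send it to the affine line $\rho\phi(x)+v=\phi'(x')$. The plane $\sigma$ determines its common lines $xd$ and $x'd$ with $\pi_0$ and $\pi'$, and hence $d$. We can therefore send it to the affine plane
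\begin{displaymath}
\rho\big(\phi_2(x)-t_d\phi_1(x)\big)+v_2-t_dv_1=\phi'_2(x')-t_d\phi'_1(x').
\end{displaymath}
By \eqref{eq:line}, each chamber goes to a complete flag. The map is injective on lines, since the image of $N$ determines $x$ and $x'$.

Prune so that each point and plane is incident with $\gtrsim n^2$ lines. A point or plane of $F^3$ is incident with $\lesssim n^2$ lines, so (V1) shows that the map has small fibers on points and on planes. Keep the member of each fiber with the most chambers, first for points and then for planes. The map is now injective, and $\gtrsim n^6$ chambers remain. This proves Theorem~\ref{thm:space}, with $q=|F|$. \qed

\section{Planes} \label{s:plane}

From here on all sets are finite, and the exponents in $\lesssim$ are absolute constants.

\subsection{Proof of Theorem~\ref{thm:plane}}

Fix an axis and a point $a$ shared by at least $n^7/K$ Desargues configurations, and consider all configurations having these. To each we assign a chamber, whose
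\begin{displaymath}
\text{point is $(bc,b'c')$}, \qquad \text{line is $(b,b')$}, \qquad \text{plane is $(o,a')$}.
\end{displaymath}
One should think of $(o,a')$ as the dilation with center $o$ that takes $a$ to $a'$. Since $b$ determines $c''$, the triple $(o,a',b)$ determines $b'$, and $(o,b,b')$ determines $a'$. Given $(b,b')$, the lines $bc$ and $b'c'$ determine one another, as they meet on the axis.

\begin{lemma}
These chambers satisfy {\rm (V1)}.
\end{lemma}

\begin{proof}
Two distinct points incident with $(b,b')$ differ in both coordinates, and so they determine $b$ and $b'$. Next, suppose $(o,a')$ is incident with distinct lines $(b_1,b'_1)$ and $(b_2,b'_2)$, so that $b_1 \ne b_2$. We must recover $(o,a')$ from them. If $b_1b'_1 \ne b_2b'_2$ then these two lines meet in $o$, and this determines $a'$. Otherwise $b_1$ and $b_2$ lie on a line that misses $a$, and so $c''_1 \ne c''_2$. The lines $b'_1c''_1$ and $b'_2c''_2$ are then distinct, as neither is the axis. They meet in $a'$, and $aa'$ meets $b_1b'_1$ in $o$.
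\end{proof}

There are at most $n^3$ points and $n^3$ planes, and each is incident with at most $n^2$ lines. Each line is incident with at most $n$ points and $n$ planes. Thus each point or plane lies in at most $n^3$ chambers, and there are at most $n^6$ chambers.

Let $r(p,\pi) \le n$ be the number of chambers containing the point $p$ and the plane $\pi$. Interchanging the letters $b$ and $c$ in a configuration gives a second chamber with the same point and plane, and the two chambers determine the configuration. Hence $\sum r(p,\pi)^2 \ge n^7/K$. The pairs with $r(p,\pi)<n/2K$ contribute at most $n^7/2K$. After discarding their chambers, at least $n^6/2K$ remain. Each point is now incident with at most $2Kn^2$ planes, and vice versa.

Theorem~\ref{thm:space} therefore embeds $\gtrsim n^6$ chambers in $\PG(3,q)$, with $q \approx n$. Fix a plane lying in $\gtrsim n^3$ of them. Its chambers give distinct flags $(b,bc)$ of the original graph, and $b$ determines $b'$. Each line $bc$ occurs with at most $2K$ lines $b'c'$, since each of the latter accounts for at least $n/2K$ points of $bc$, and these sets are disjoint. Keep the most common one. We obtain a subgraph with $\gtrsim n^3$ flags that embeds in the dual of $\PG(2,q)$, which is isomorphic to $\PG(2,q)$. \qed

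\subsection{The converse}

In this subsection, we assume that $n$ exceeds a suitable power of $K$. Fix a line $L$ in an $n$-plane. A flag is \defn{affine} if its point is not on $L$ and its line meets $L$; the point of intersection is the direction of the line. A \defn{quadrangle} consists of four points and six distinct lines joining them in pairs by affine flags. Its \defn{pattern} is the list of its six directions.

\begin{lemma} \label{lem:quad}
We have the following:
\begin{enumerate}[(a)]
\item Any set of $\gtrsim n^3$ affine flags contains $\gtrsim n^8$ quadrangles.
\item If some $\gtrsim n^8$ quadrangles have only $\lesssim n^5$ patterns, then there are $\gtrsim n^9$ Desargues configurations with axis $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Prune so that all points have degree $\gtrsim n$. By Cauchy--Schwarz, any set $S$ of $\gtrsim n^2$ of these points contains $\gtrsim n^4$ collinear pairs. Thus $\gtrsim n^2$ points of $S$ are each collinear with $\gtrsim n^2$ points of $S$. Applying this three times, we get $\gtrsim n^8$ pairwise collinear quadruples. Only $O(n^7)$ of them have three points on a line.

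(b) By Cauchy--Schwarz, there are $\gtrsim n^9$ pairs of distinct quadrangles $oabc$ and $oa'b'c'$ with the same first point and the same pattern. A quadrangle is determined by its pattern and any two of its points, so $a \ne a'$, $b \ne b'$, and $c \ne c'$. We have $oa=oa'$, $ob=ob'$, and $oc=oc'$. Corresponding sides of the two triangles are thus distinct, and they meet on $L$ in three distinct points. Each pair therefore gives a Desargues configuration.
\end{proof}

\begin{proposition} \label{prop:converse}
Suppose that an $n$-plane with at least $n^3/K$ flags is a subgraph of $\PG(2,q)$, where $q \le Kn$ and $n \ge K^C$. Then it contains at least $K^{-C}n^{11}$ Desargues configurations.
\end{proposition}

\begin{proof}
Prune to minimum degree $\gtrsim n$. Each of the $\gtrsim n^2$ remaining lines $L$ has $\gtrsim n^3$ affine flags. In $\PG(2,q)$ there are at most $q^8$ quadrangles, and the $q^2(q-1)$ maps $p \mapsto \rho p+v$ of the complement of $L$ permute them freely and preserve patterns. There are thus $\lesssim n^5$ patterns. Apply Lemma~\ref{lem:quad} to each $L$.
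\end{proof}

\section{Jacobi sums} \label{s:jacobi}

Let $J$ be as in Theorem~\ref{thm:jacobi}, let $X$ be as in \eqref{eq:X}, and put $G=\hat{M}$. We may assume that $m$ exceeds a suitable power of $K$, as otherwise a single pair $(s,t)$ suffices. Condition (R) can be written as
\begin{displaymath}
|mJ(\alpha,\beta)|^2=m+1-m\big(\delta(\alpha)+\delta(\beta)+\delta(\alpha\beta)\big)+m^2\delta(\alpha)\delta(\beta).
\end{displaymath}
Fourier inversion shows that $|X|=m-1$, and that an element $(x,y) \ne (1,1)$ of $G^2$ is a quotient of two members of $X$ in exactly one way, unless $x=1$, $y=1$, or $x=y$, in which case there is no way. Define a partial operation on $G$ by setting $x \oplus y=z$ when $(x/z,y/z) \in X$. Its graph is Latin, and multiplication distributes over it.

Form a graph with points $(x,y) \in G^2$ and lines $(d,b) \in G^2$, which are joined when $y=dx \oplus b$. This is the condition $st \in X$, where $s=(x/y,1/y)$ and $t=(d,b)$. For each $d$, add a point lying on all the lines $(d,b)$, and add a line $L$ through these new points. By the previous paragraph, the result is an $(m+1)$-plane.

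\begin{lemma} \label{lem:jac}
This graph has $\gtrsim m^9$ Desargues configurations with axis $L$.
\end{lemma}

\begin{proof}
The function $m^2J(\alpha,\beta)J(\alpha\beta,\gamma)$ is the Fourier transform of the set of solutions to $(x \oplus y) \oplus z=1$. Likewise, $m^2J(\alpha,\beta\gamma)J(\beta,\gamma)$ corresponds to $x \oplus (y \oplus z)=1$. By (B$'$) and Parseval's identity, there are at least $m^2/K$ common solutions. Rescaling gives at least $m^3/K$ associative triples. By Cauchy--Schwarz, there are $\gtrsim m^4$ pairs of associative triples $(w,b,k)$ and $(w,e,b')$ with $b \oplus k=e \oplus b'$. Each pair satisfies
\begin{equation} \label{eq:assoc}
(w \oplus b) \oplus k=(w \oplus e) \oplus b'.
\end{equation}
For $f=(g,h,k) \in G^3$, define injective partial maps on points and on lines by
\begin{displaymath}
(x,y) \mapsto \big(g(x \oplus h),\,g(y \oplus k)\big), \qquad (d,b) \mapsto (d,gb'), \quad \text{where $dh \oplus b'=b \oplus k$.}
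\end{displaymath}
Take a pair as in \eqref{eq:assoc}, choose any $d$ and $g$, and put $x=w/d$ and $h=e/d$. Then $f$ takes the flag with point $(x,w \oplus b)$ and line $(d,b)$ to a flag. This gives $\gtrsim m^6$ pairs consisting of an $f$ and an affine flag that it takes to a flag. By Lemma~\ref{lem:quad}(a), there are $\gtrsim m^{11}$ pairs consisting of an $f$ and a quadrangle that it takes to a quadrangle, necessarily with the same pattern.

A quadrangle and its image determine $f$. Indeed, two of its points have distinct first coordinates $x_1$ and $x_2$. If these are sent to $x'_1$ and $x'_2$, then $(g,gh)$ is the line through $(x_1,x'_1)$ and $(x_2,x'_2)$, and a second coordinate then gives $k$. It follows that $\gtrsim m^8$ quadrangles each share their pattern with $\gtrsim m^3$ others. There are at most $m^8$ quadrangles, and so $\lesssim m^5$ such patterns. Apply Lemma~\ref{lem:quad}(b).
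\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jacobi}]
By Lemma~\ref{lem:jac} and Theorem~\ref{thm:plane}, a subgraph with $\gtrsim m^3$ flags embeds in the projective plane over a field $F$ with $|F| \approx m$. Discard the $O(m^2)$ flags that involve added points. Choose affine coordinates at random. With probability $1-O(1/|F|)$, a given flag has a finite point $(u_1,u_2)$ and a line that misses the origin. Such a line has a unique equation $u_1v_1+u_2v_2=1$. For some choice of coordinates this holds for half of the flags, and it defines the maps $u$ and $v$.
\end{proof}

\end{document}
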